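\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\dfn#1{\textbf{\emph{#1}}}
\def\proof{\noindent{\it Proof.}\enspace}
\def\endofproof{\nobreak\hfill$\blacksquare$\goodbreak}
\def\sep{\begin{center}------ O ------\end{center}}
\def\step#1{\medskip\noindent{\it #1}\enspace}
\def\RR{\mathcal R}
\def\Sub{\mathcal S}
\def\ZZ{\mathcal Z}
\def\YY{\mathcal Y}
\def\PP{\mathcal P}
\def\E{\mathbf E}
\def\pr{\mathrm{pr}}
\def\core{\mathrm{core}}
\def\one{\mathbf 1}

\begin{document}
\title{A Measurable Tarski Monster}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an ergodic probability-measure-preserving equivalence relation that has property (T), and so is non-amenable, but all of whose proper ergodic subrelations are hyperfinite. We also obtain a non-amenable II$_1$ factor in which every proper subfactor containing a given Cartan subalgebra is hyperfinite.
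\end{abstract}

\noindent{\small\textbf{2020 Mathematics Subject Classification}: 37A20, 20F67, 46L36, 05C80}

\bigskip

Ol'shanskii's solution of von Neumann's problem \cite{Ol80} gave more than was asked for: a non-amenable group all of whose proper subgroups are cyclic. Such groups are called Tarski monsters. In measurable group theory subgroups are replaced by subrelations, which are far more plentiful. Gaboriau and Lyons \cite{GL09} found a free action of $\mathbf F_2$ inside the orbits of a Bernoulli shift of any non-amenable group. This was extended to Bernoulli extensions of equivalence relations in \cite{BHI18}, and to all Bernoulli shifts in \cite{Bo19}.

Gaboriau and Lyons asked whether every non-amenable ergodic relation has a non-amenable treeable ergodic subrelation. Jiang and Wu \cite{JW26} have just answered in the negative, using the non-amenability of Thompson's group \cite{OAI26}. Their relation does not have property (T), and it has proper non-amenable ergodic subrelations, such as the one generated by the commutator subgroup. We prove the measurable counterpart of Ol'shanskii's full theorem.

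All relations below have countable classes and preserve a probability measure, and null sets are ignored. One can always make a subrelation of $\RR$ by cutting the space into pieces and restricting $\RR$ to each piece. We show that there may be no other way to make a non-amenable one.

\begin{theorem}\label{main}
There is an ergodic relation $\RR$ on a standard probability space $\Omega$, with infinite classes and property (T), such that the following holds. For every subrelation $\Sub\subset\RR$ there is a countable partition of $\Omega$ into $\Sub$-invariant sets $\Omega_0,\Omega_1,\dots$ with
\[
\Sub|\Omega_0\ \text{hyperfinite},\qquad \Sub|\Omega_i=\RR|\Omega_i\quad(i\ge1).
\]
In particular, $\RR$ is non-amenable and every proper ergodic subrelation of $\RR$ is hyperfinite.
\end{theorem}

This will follow from a statement about representations.

\begin{theorem}\label{reps}
Every non-elementary hyperbolic group has an ergodic probability-measure-preserving action whose orbit relation $\RR$ has infinite classes, has property (T), and satisfies the following. If a unitary representation of $\RR$ has no non-zero invariant section, then neither does its restriction to any nowhere amenable subrelation of any $\RR|A$. Every such $\RR$ satisfies Theorem~\ref{main}.
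\end{theorem}

\begin{corollary}\label{cor}
Every treeable subrelation of $\RR$ is hyperfinite. A non-amenable ergodic relation that embeds in a restriction of $\RR$ is isomorphic to a restriction of $\RR$. A cocycle from $\RR$ to a Polish group either is a coboundary or has hyperfinite kernel.
\end{corollary}

\begin{corollary}\label{factor}
The II$_1$ factor $L(\RR)$ is non-amenable, and each of its proper subfactors containing $L^\infty(\Omega)$ is hyperfinite.
\end{corollary}

The relation is a limit of random hyperbolic graphs. At each stage we take one non-amenable random walk and draw a random forest along it. We then close up the trees into finite graphs with good expansion, without changing the local statistics. From then on, any subrelation containing most steps of that walk must be large. Which paths get closed depends on the random colours, so this is not a quotient of the group. The main work is to construct the invariant measure after the closing (Proposition~\ref{fill}).

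Several ideas are borrowed. The induction follows Ol'shanskii's plan. Expanders as relators, and their use for spectral gap, come from Gromov \cite{Gr03}. The closing is modelled on Dehn filling of groups \cite{Os07}, and Lemma~\ref{mill} is the windmill argument of \cite{DGO17}. Lemma~\ref{ess} is an analogue of the theorem of Chifan and Ioana \cite{CI10}, proved in the manner of Haagerup's inequality. Finite graphs with exact local statistics appear in \cite{Bo03}, and the use of a small spectral radius follows \cite{PS00,GL09}. We use nothing from \cite{JW26,OAI26}.

\sep

A graph is \dfn{$\delta$-hyperbolic}, with $\delta\ge1$, if its geodesic triangles are $\delta$-slim. Write $N_s(X)$ for the $s$-neighbourhood of $X$. We call $X$ \dfn{$\kappa$-convex} if every geodesic with ends in $X$ lies in $N_\kappa(X)$. We use the following standard facts.

\begin{itemize}
\item[(H1)] If $X$ is $\kappa$-convex and $s\ge\kappa$, then $N_s(X)$ is $2\delta$-convex. If $X$ is listed by increasing distance from one of its points, its initial segments are $(\kappa+\delta)$-convex.
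\item[(H2)] Local quasi-geodesics are quasi-geodesics, when the local scale is large in terms of their constants and $\delta$. Hence a coarsely connected set that is $\kappa$-convex at a large enough scale is $\kappa^+$-convex, where the scale and $\kappa^+$ depend only on $\delta$, $\kappa$ and the connectivity constant. In particular, for large $r$, the $\kappa$-convexity of $X$ or of $X\cup\{v\}$ can be read from $N_r(X)$.
\item[(H3)] Suppose the fundamental group of a graph is normally generated by loops of length at most $s$, and triangles of diameter at most $\sigma(\delta,s)$ are $\delta$-slim. Then the graph is hyperbolic, with a constant depending only on $\delta$ \cite[Th.~A.1]{Co14}.
\item[(H4)] In a $\delta$-hyperbolic graph, turn each member of a family of $\kappa$-convex sets into a clique. The new graph is hyperbolic, and old and new geodesics with the same ends are Hausdorff close in the new metric. The constants depend only on $\delta$ and $\kappa$ \cite[Prop.~2.6]{KR14}.
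\end{itemize}

\sep

\noindent\textbf{\large Proofs}

\medskip
Every non-elementary hyperbolic group has an infinite hyperbolic quotient with property (T) \cite{Ol93}. So fix such a group $G$ and a finite symmetric generating set. Let $M$ be the lazy simple random walk. There is $c_0>0$ such that, in any representation of $G$, the norm of $M$ on the complement of the invariant vectors is at most $1-c_0$.

A \dfn{network} is an infinite transitive $G$-set coloured by a finite alphabet, viewed as a labelled Schreier graph. Isomorphisms preserve labels and colours, so automorphisms act freely. A \dfn{random network} is a $G$-invariant probability measure $\mu$ on rooted networks, with root $o$. It satisfies the mass-transport principle. We write $\ZZ$ for the set of networks in its support. A rule is \dfn{local} if it is equivariant and looks only a bounded distance away.

A system of \dfn{stars} assigns to each vertex $x$ of each $Z\in\ZZ$ a connected set $x^*$ of bounded size, containing $x$ and its neighbours, with $y\in x^*\Leftrightarrow x\in y^*$. We require stars to be recognizable: if the graph induced on $x^*$ is embedded as an induced subgraph of some $Z'\in\ZZ$, its image is the star of the image of $x$. Joining $x$ to the points of $x^*$ defines a metric $d$. Neighbourhoods, geodesics and convexity refer to $d$.

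Given $r$, the \dfn{patch} of $X\subset Z$ is the labelled coloured graph induced on $N_r(X)$, with $X$ marked. Patches are recognizable, since stars are. Balls \emph{in a patch} are measured in its own path metric. For finite convex $X$, let $\mu[X]$ be the probability that its patch occurs with a specified point of $X$ at the root.

We call $\mu$ \dfn{Markov} if it has stars for which all $Z\in\ZZ$ are $\delta$-hyperbolic, and if the following hold for $\kappa=4\delta$, some $r$ as in (H2), and some $\rho$.

\begin{itemize}
\item[(M1)] Let $X$ and $X\cup\{v\}$ be finite and $\kappa$-convex. The \dfn{outcomes} at $v$ are the patches of $X\cup\{v\}$ in all networks of $\ZZ$ that contain the patch of $X$. They arise by attaching vertices and edges to the $\rho$-ball about $v$ in the patch of $X$, and the set of attachments that occur depends only on this ball.
\item[(M2)] For finite $\kappa$-convex $X$, the number $\mu[X]$ is rational and equals
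\[
w(X):=\prod_{x\in N_r(X)}\psi(\text{the $\rho$-ball about $x$ in the patch of $X$}),
\]
for a fixed positive function $\psi$.
\end{itemize}

These properties then hold for every $\kappa$ and all large $r$, with other $\rho$ and $\psi$. Indeed, if they hold for $r_0$, apply them to the $2\delta$-convex set $N_{r-r_0}(X)$, and add the points of $N_{r-r_0}(v)$ in order of distance from $v$. By (H1) and compactness, (M1) extends to infinite $X$. The Cayley graph of $G$ is Markov, with $\psi=1$. Adding independent uniform colours to a Markov measure gives a Markov measure with the same stars.

\begin{lemma}\label{develop}
Let $\mu$ be Markov, fix $\kappa$, and let $r$ be large. For every $L$ there is $\rho$ with the following property. Let $\Pi$ be a finite connected marked graph, each of whose $\rho$-balls is a ball in the patch of a $\kappa$-convex set. Then $\Pi$ is the patch of a subset of $H\backslash Z$, where $Z\in\ZZ$, the non-trivial elements of $H\le\mathrm{Aut}(Z)$ move every vertex by more than $L$, and $\pi_1(\Pi)\to H$ is onto.
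\end{lemma}

\proof
Patches of $\kappa$-convex sets are uniformly quasi-isometrically embedded, hence uniformly hyperbolic. So there is $L_0$ such that a loop in a ball of such a patch contracts, near that ball, through loops of length at most $L_0$. Let $\widetilde\Pi$ be the cover of $\Pi$ corresponding to the normal subgroup generated by loops of length at most $L_0$. Let $H$ be its deck group and $\widetilde B$ its marked set. For large $\rho$, the covering is injective on balls of radius $\rho/3$.

Stars define a graph structure on $W=N_{r/2}(\widetilde B)$. Locally $W$ is the $r/2$-neighbourhood of a $\kappa$-convex set, in which path distance exceeds $d$ by $O(\delta)$. Also $W$ is simply connected at a scale independent of $\rho$. By (H3) and (H2), $W$ is hyperbolic and $\widetilde B$ is convex in it, with constants depending only on $\delta$ and $\kappa$.

List $\widetilde B$ by distance in $W$ from one of its points. Suppose the patch of an initial segment occurs in $\ZZ$. By (H1) and (H2), the segment is convex there, as is its union with the next point $v$, again with constants independent of $r$. A large ball about $v$ in $\widetilde\Pi$ also occurs in $\ZZ$, so by (M1) the attachment prescribed by $\widetilde\Pi$ is an outcome. By induction and compactness, $\widetilde\Pi$ is the patch of a convex set in a network of $\ZZ$.

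Now enlarge $\widetilde B$ by one $H$-orbit at a time, in order of distance from $\widetilde B$. The sets obtained are uniformly convex. The points of an orbit $Hv$ are far apart, because their projections to $\widetilde B$ are. So by (M1) and compactness we may change the network, keeping the current patch, so that the outcome is the same at all points of $Hv$. The action of $H$ then extends to the larger patch. The union of these patches is the required $Z$, and projection to $\widetilde B$ gives the bound on displacement.
\endofproof

\sep

A local symmetric stochastic kernel $P$ acts on each $\ell^2(Z)$, and it acts on $L^2(\mu)$ by moving the root.

\begin{lemma}\label{ess}
Let $\mu$ be Markov. If $P$ has norm at most $\theta$ on every $\ell^2(Z)$, then its essential spectral radius on $L^2(\mu)$ is at most $\sqrt\theta$.
\end{lemma}

\proof
Let $E_j$ be the conditional expectation given the graph induced on $N_j(o)$, and put $\partial_j=E_j-E_{j-1}$. These have finite rank. Fix $s$, and let $t=O(s)$ bound the range of $P^s$. Then $\partial_kP^s\partial_j=0$ for $|j-k|>t$. We show that for all large $j,k$,
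\begin{equation}\label{block}
\|\partial_kP^s\partial_j\|\le C(t\theta^s)^{1/2},
\end{equation}
with $C$ independent of $s$. The essential norm of $P^s$ is then $O(t^{3/2}\theta^{s/2})$, which proves the lemma.

Let $f=\partial_jf$ and $f'=\partial_kf'$. Put $X=N_{j-1-r}(o)$. For $b\in N_t(o)$, let $U_b$ be the set of points $z$ on the boundary sphere of $X$ with $d(o,b)+d(b,z)\le d(o,z)+c$, where $c$ is a large multiple of $\delta$. Let $f_b$ be the conditional expectation of $f$ given the patch of $X\cup N_{2t+1}(U_b)$.

Suppose $b,b'$ are equidistant from $o$ and $d(b,b')$ exceeds a suitable constant. For large $j$, the sets $U_b$ and $U_{b'}$ are far apart. Reveal their neighbourhoods one point at a time. By (M1) and (M2), the two results are conditionally independent given the patch of $X$. Since $E_{j-1}f=0$, the functions $f_b$ and $f_{b'}$ are conditionally orthogonal. Thus
\[
\E\sum_b f_b^2\le C't\,\|f\|^2 .
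\]

Consider $\E\sum_yP^s(o,y)f(o)f'(y)$. Only pairs with $|j-k|\le d(o,y)$ contribute. For such a pair choose, by a local rule, a point $b$ on a geodesic $[o,y]$ at distance $\lfloor(j-k+d(o,y))/2\rfloor$ from $o$. If $z\in N_k(y)$ and $d(o,z)\ge j$, the Gromov product $(z|y)_o$ is at least $d(o,b)$. Hence $N_k(y)$ lies in the patch of $X\cup N_{2t+1}(U_b)$, and we may replace $f(o)$ by $f_b(o)$. Symmetrically, we may instead replace $f'(y)$ by $f'_b(y)$.

Every finite non-empty set $U$ has a point $x$ with $P^s(x,U)\le\theta^s$. So each ball $N_t(b)$ can be ordered, by a local rule, so that every point sends mass at most $\theta^s$ to the points not preceding it. If $y$ does not precede $o$ in the order of $b$, make the first replacement. By Cauchy--Schwarz, these pairs contribute at most $(\theta^s\,\E\sum_bf_b^2)^{1/2}\|f'\|$. For the other pairs, move the root to $y$ and make the second replacement. This proves \eqref{block}.
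\endofproof

\sep

Let $I$ be a finite set. For $(x,i)\in Z\times I$, call $x$ its \dfn{site} and $i$ its \dfn{index}. A \dfn{separated forest} is a local rule giving a graph $F$ on $Z\times I$, for each $Z\in\ZZ$, such that for some constants $\lambda,\Delta$:
\begin{itemize}
\item a vertex and its neighbours all have different indices;
\item each component is a tree, whose site map is a $(\lambda,\lambda)$-quasi-isometric embedding;
\item the nearest-point projection of one tree to another has diameter at most $\Delta$.
\end{itemize}
When speaking of $d$, we identify a tree with its set of sites. Write $\pr_T$ for the projection to $T$ and $d_T(x,y)=d(\pr_Tx,\pr_Ty)$.

Given $g$, let $\YY$ be the class of quotients $Y=N\backslash Z$ of the following kind. We have $Z\in\ZZ$, and $N\le\mathrm{Aut}(Z)$ is generated by subgroups $N_T$, one for each tree, with $nN_Tn^{-1}=N_{nT}$ for $n\in N$. Each $N_T$ preserves $T$, and its non-trivial elements move the sites of $T$ by at least $g$. Some or all of the $N_T$ may be trivial.

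\begin{lemma}\label{mill}
Let $g$ be large in terms of $\delta,\lambda,\Delta$. For $x\in Z$ and $1\ne h\in N$, there are a tree $T$ and $n\in N_T$ with
\[
d_T(x,hx)\ge g/2,\qquad d(x,nhx)<d(x,hx).
\]
In particular $d(x,hx)\ge g/3$. Moreover, $Y$ is infinite.
\end{lemma}

\proof
Here $O(1)$ depends only on $\delta,\lambda,\Delta$. We recall three facts about projections. If $d_T(x,y)$ is large, then $[x,y]$ follows $T$ for a length $d_T(x,y)-O(1)$, and
\[
d(x,y)=d(x,T)+d_T(x,y)+d(y,T)+O(1).
\]
A $2\delta$-convex set farther than some $c_1=O(1)$ from $T$ has projection of diameter $O(1)$. For $T\ne T'$ and any $z$, one of $d_T(T',z)$ and $d_{T'}(T,z)$ is $O(1)$.

Fix a large constant $c$, and let $g\gg c$. Starting from $(\{x\},\emptyset,1)$, we build increasing triples $(W,\mathcal T,H)$ with these properties: $\mathcal T$ is an $H$-invariant set of trees; the $N_T$ with $T\in\mathcal T$ generate $H$; the set $W$ is $H$-invariant and $2\delta$-convex; and $\pr_TW$ has diameter at most $c$ for $T\notin\mathcal T$.

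Let $\mathcal N$ be the set of trees outside $\mathcal T$ within distance $c_1$ of $W$. Let $W^+$ be the union of $N_{c_1}(W)$ and these trees. It is $O(1)$-convex. Define $W_T^+$ in the same way, omitting $T$. Let $H'$ be generated by $H$ and the $N_T$ with $T\in\mathcal N$. Its elements have the form $n_1\cdots n_jh$, where $h\in H$, $1\ne n_i\in N_{T_i}$, $T_i\in\mathcal N$ and $T_i\ne T_{i+1}$. For $j\ge1$ and $z\in n_1\cdots n_jW^+_{T_j}$ we claim:
\begin{itemize}
\item[$(*)$] $\pr_{T_1}z$ is within $O(c)$ of $n_1\pr_{T_1}W$, and $\pr_Tz$ is within $O(c)$ of $\pr_TW$ for every other $T\in\mathcal N$.
\end{itemize}
The first statement is clear for $j=1$. It gives $d_{T_1}(T,z)\ge g-O(c)$, so $d_T(T_1,z)=O(1)$, which is the second statement. The second statement for $j$ gives the first for $j+1$. This proves $(*)$. It gives the two inequalities for elements of $H'\setminus H$, with $T=T_1$ and $n=n_1^{-1}$.

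Up to translation, two points of $H'W^+$ have the form $y$ and $n_1\cdots n_jy'$ with $y,y'\in W^+$. Take $j$ minimal. If $j\ge1$, then $y\in W^+_{T_1}$ and $y'\in W^+_{T_j}$. By $(*)$, a geodesic between the two points follows each tree $n_1\cdots n_{i-1}T_i$ for a length $g-O(c)$. Choose a point $x_i$ on each such stretch. Consecutive points of $y,x_1,\dots,x_j,n_1\cdots n_jy'$ are $O(1)$-close to a common translate of $W^+$. So $H'W^+$ is $O(1)$-convex.

Put $\mathcal T'=H'(\mathcal T\cup\mathcal N)$, and let $T\notin\mathcal T'$. Every translate of $W^+$ has projection of diameter $O(1)$ to $T$. If the geodesic follows $T$ for a while, that stretch overlaps each of the preceding stretches by $O(1)$. We may therefore choose the $x_i$ outside it, and so its length is $O(1)$. Thus an $O(1)$-neighbourhood $W'$ of $H'W^+$ gives the next triple $(W',\mathcal T',H')$. We may assume $W'\supset N_1(W)$, so the groups $H$ exhaust $N$. The inequalities follow.

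A non-trivial element of $H$ cannot preserve a tree $T\in\mathcal N$, since it would preserve the small set $\pr_TW$. With $(*)$, this shows that $H'$ is the free product of $H$ and one $N_T$ for each $H$-orbit in $\mathcal N$. Each $N_T$ acts freely on a tree, so $N$ is free. If $Y$ were finite, a finite-index subgroup of $G$ would map onto $N$. Property (T) would force $N=1$, whereas $Z$ is infinite.
\endofproof

\sep

Given $r$ and $R$, the \dfn{type} of a vertex $u$ of $F$ is the patch of the sites of its $R$-ball in $F$, with $u$ distinguished. For large $r$, the type determines that ball. Let $q(\tau)$ be the probability that $(o,i)$ has type $\tau$, for uniform $i\in I$.

A \dfn{model} is a finite graph $\Theta$ whose vertices carry types, with three properties. Each type $\tau$ has frequency exactly $q(\tau)$. Each vertex has exactly one neighbour of each index prescribed by its type, and no others. Adjacent vertices carry a pair of types that occurs on adjacent vertices of $F$.

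\begin{proposition}\label{fill}
Let $\mu$ be Markov and $F$ a separated forest. Choose $r$, $R$, $g$ large enough, in this order, and let $\Theta$ be a model of girth at least $\lambda(g+\lambda)$. Then there is a Markov measure $\mu'$ such that:
\begin{itemize}
\item[(i)] its balls of radius $g/10$ occur in $\ZZ$, so that $F$ and types are defined for $\mu'$;
\item[(ii)] the patch of $\{o\}$ has the same law under $\mu'$ as under $\mu$;
\item[(iii)] under $\mu'$, the rooted typed component of $(o,i)$, for uniform $i$, has the law of the component of a uniform vertex of $\Theta$.
\end{itemize}
\end{proposition}

\proof
The constants below are chosen in the order $\delta',k,\kappa,r,\rho,R,g$. By Lemma~\ref{mill}, each $Y\in\YY$ is isomorphic to its cover $Z$ on balls of radius $g/10$. The components of $F$ in $Y$ are called \dfn{cells}. They may be infinite.

\step{Step 1. Closed chains lift.}
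A \dfn{piece} is a $d$-edge or a path in $F$. Consider a closed chain of pieces in $Y$, their number being bounded independently of $g$. We claim that it lifts to a closed chain in $Z$, after some $F$-paths longer than $R$ are replaced by $F$-paths with the same ends.

Among all such replacements, choose one whose lift, from $x$ to $hx$, minimizes $d(x,hx)$. If $h\ne1$, take $T$ and $n$ from Lemma~\ref{mill}. Edges, short $F$-paths and paths in other trees all have bounded projection to $T$. So one of the pieces is a long path in $T$. Apply $n$ to the end of that piece and to the rest of the chain, and reconnect inside $T$. The new lift ends at $nhx$, a contradiction.

\step{Step 2. The new metric.}
A \dfn{tile} is the $r$-neighbourhood of a vertex or of a cell. Let $Y^\#$ be the graph in which two vertices are adjacent when they share a tile. For large $r$, the tiles of $Z$ are $2\delta$-convex. So (H4) applies to $Z^\#$, with constants independent of $r$. Let $c_2$ be its Hausdorff constant.

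An edge of $Y^\#$ is a chain of at most $2r+1$ pieces. By Step 1, geodesic triangles of bounded size lift to $Z^\#$, so they are uniformly slim. The group $N$ is generated by elements that move some vertex within a tile. Hence the fundamental group of $Y^\#$ is normally generated by images of short loops of $Z^\#$. By (H3), $Y^\#$ is $\delta'$-hyperbolic, with $\delta'$ independent of $r,R,g$.

Put $\kappa'=6\delta'$. Choose $k>c_2+3\kappa'+2$ so large that $\kappa'$-convexity in $Y^\#$ can be read from $(k-1)$-neighbourhoods. Write $Q^j$ for the $j$-neighbourhood of $Q$ in $Y^\#$. The cells \dfn{exposed} by $Q$ are those that meet $N_r(Q^{k-1})$. Let $\core(Q)$ be the union of $N_r(Q^{k-1})$ and their sites. Then $Q^k=N_r(\core(Q))$.

\step{Step 3. Exploration.}
Let $Q$ and $Q\cup\{v\}$ be finite and $\kappa'$-convex in $Y^\#$, where $Q$ may be empty. We pass from $\core(Q)$ to $\core(Q\cup\{v\})$ by listing $\core(\{v\})$ as follows. List $N_r(v)$ layer by layer, and expose the cells that meet it. List the $2r$-neighbourhood of the result layer by layer, and expose the cells that meet it. Continue for $k$ rounds in all. Skip points and cells that are already present, and break ties by a fixed rule.

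To expose the cell $C$ of an $F$-vertex $u$ whose site is present, first add the sites of the $R$-ball $C_R$ about $u$, in order of $F$-distance. Then add the rest of $C$ at once. So there are \dfn{vertex moves} and \dfn{cell moves}. We also allow a cell through $v$ to be exposed before anything else is done.

A \dfn{state} is the current set $B$ with its list of exposed cells. Every point of $B$ is joined to $Q\cup\{v\}$ by a chain in $B$ of at most $2k+1$ segments. Each segment is a geodesic of length at most $2r$, an $F$-path in an exposed cell, or an $F$-path of length at most $R$. We claim the following, for any $L$ and $s$ fixed before $g$.
\begin{itemize}
\item[(a)] Every geodesic of length at most $L$ with ends in $B$ lies in $N_{\kappa_0}(B)$, where $\kappa_0$ depends only on $\delta,\lambda,k$.
\item[(b)] Let $u,u'$ lie in one cell $C$. Suppose either that their sites are within $s$ of each other, or that $C$ is not exposed, no exposure is in progress, and both sites are within $s$ of $B$. Then the $F$-distance from $u$ to $u'$ is at most $c(s)$, which is independent of $R$ and $g$.
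\end{itemize}

For (a), join the ends of the geodesic by chains to $a_0,b_0\in Q\cup\{v\}$, and join $a_0$ to $b_0$ by a geodesic of $Y^\#$. The closed chain obtained has boundedly many pieces, so it lifts. By (H4), a $d$-geodesic between the lifts of $a_0$ and $b_0$ projects into $(Q\cup\{v\})^{\kappa'+c_2}\subset Q^{k-1}\subset B$. (If $Q$ is empty, then $a_0=b_0$.) The other segments project into $B$ as well. Now (a) follows from the slimness of polygons with $O(k)$ sides.

For (b), form the same chain, closed up by a path in $C$. The geodesic from $a_0$ to $b_0$ uses only exposed cells. After lifting, every piece other than the path over $C$ has bounded projection to the tree containing that path. The number of pieces is bounded in terms of $s,r,k$. This gives (b). The case of two close sites is the same, with a shorter chain.

Enlarge $\kappa_0$ so that subtrees are $\kappa_0$-convex, and put $\kappa=2\kappa_0+\delta$. By (a), the lift of $B$, intersected with a ball of radius $L/2$ about one of its points, is $\kappa$-convex in $Z$. Choose $r$ large enough for (M1), (M2) and Lemma~\ref{develop} with this $\kappa$, and so that $N_r(x)$ determines the $F$-edges at $x$. Then the patch of $B$ is locally the patch of a $\kappa$-convex set. So the product $w(B)$ of (M2) is defined.

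\step{Step 4. Weights.}
Adjacent types agree on their overlap. In a tree of $F$, the $r$-neighbourhoods of two sites can meet or be adjacent only if the $F$-distance is bounded in terms of $r$. So, for large $R$, the types along a component $C$ of $\Theta$ glue to a marked graph $\Pi(C)$. The part of $\Pi(C)$ over the $R$-ball about any vertex is the type of that vertex. By (b), a cell isomorphic to $C$ has patch $\Pi(C)$. Let $w(C)$ be the product of (M2) for $\Pi(C)$.

For $u\in C$, let $q(C)$ be $|I|$ times the proportion of vertices of $\Theta$ whose rooted component is isomorphic to $(C,u)$. This does not depend on $u$. Call a state \dfn{filled} if all its exposed cells are isomorphic to components of $\Theta$. Its \dfn{weight} is
\begin{equation}\label{weight}
w'(B)=w(B)\prod_{C\text{ exposed}}\frac{q(C)}{w(C)}.
\end{equation}

From now on $Q$ and $Q\cup\{v\}$ are $5\delta'$-convex. Take a filled state and its next move. Perform the move in all $Y\in\YY$ that contain the patch of the state, and collect the filled states that result. Convexity of $Q$ and $Q\cup\{v\}$ is read from the patch, so (a) and (b) hold in all these $Y$. We claim:
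\begin{itemize}
\item[(c)] The results are determined by a bounded part of the patch around the move, and their weights are rational multiples of $w'(B)$ that sum to $w'(B)$.
\end{itemize}
We first describe a list of candidates containing all the results.

For a vertex move, the candidates are the attachments given by (M1) for a local lift of $B$. The cell factors in \eqref{weight} do not change. By (M2), the ratios of weights are conditional probabilities for $\mu$, so they are rational and sum to $1$.

For a cell move, write the current set as $B_0\cup C_R$, where $B_0$ is the set present before the exposure began. Let $\tau$ be the type of $u$. The candidates are obtained by gluing $\Pi(C)$ to the current patch along $\tau$, for each rooted component $(C,u)$ of $\Theta$ with root of type $\tau$. By (b), if $R$ is large, $B_0$ is far from the vertices at $F$-distance more than $R/2$ from $u$. So every result is a candidate. For the same reason, no local factor sees both $B_0$ and $C\setminus C_R$, and therefore
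\[
\frac{w(B_0\cup C)}{w(B_0\cup C_R)}=\frac{w(C)}{w(C_R)},
\qquad
\frac{w'(B_0\cup C)}{w'(B_0\cup C_R)}=\frac{q(C)}{w(C_R)}.
\]
By (M2), $w(C_R)=|I|q(\tau)$. This is the sum of the $q(C)$, since $\Theta$ has exact frequencies.

It remains to show that every candidate $\Pi$ occurs in $\YY$. Its fundamental group is normally generated by loops that follow exposed cells and loops of length at most $L_1$, where $L_1$ is independent of $R$ and $g$. To see this, build the patch by moves from a single point, passing through the initial segments of $Q$, which are $\kappa'$-convex. A vertex move creates only short loops. For a cell move, apply van Kampen's theorem; loops in $\Pi(C)$ are homotopic, through short loops, to loops that follow $C$.

Take $\rho$ from Lemma~\ref{develop} for a displacement exceeding $L_1$ and $10r$, and take $R\gg c(10\rho+10r)$. Every $\rho$-ball of $\Pi$ is a ball in the patch of a $\kappa$-convex set. For a vertex move this follows from (a), at a scale much larger than $\rho$, and (M1). For a cell move, each ball is a ball of the current patch or of $\Pi(C)$.

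Hence $\Pi$ is a patch in some $H\backslash Z$. The short loops are trivial in $H$. So $H$ is generated by the stabilizers of the trees lying over exposed cells. Let these be the $N_T$, and let the other $N_T$ be trivial. The girth of $\Theta$ gives the required displacement, so $H\backslash Z\in\YY$. This proves (c).

\step{Step 5. The measure.}
Explore larger and larger balls of $Y^\#$ about $o$, starting with the patch of $\{o\}$, whose weights sum to $1$. By (c), the weights of the filled states $\core(\{o\}^n)$ form a consistent sequence of probability distributions. They define a measure $\mu'$ on rooted networks. These networks are infinite, because the members of $\YY$ are. The support $\ZZ'$ consists of the networks all of whose balls are filled patches.

Take $\{x\}^1$ as the new star of $x$. It has bounded size, and it is recognizable because the old stars and the $F$-edges are. By Step 2, the networks of $\ZZ'$ are $\delta'$-hyperbolic.

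Let $Q\ni o$ be finite and $4\delta'$-convex, with filled core. Pass from $Q$ to a large ball by adding points in order of distance from $o$. The intermediate sets are $5\delta'$-convex, so (c) gives
\[
\mu'[Q]=w'(\core(Q)).
\]
The right side does not depend on which point of $Q$ is the root. Applied to balls, this shows that $\mu'$ is $G$-invariant.

The core is determined locally by $Q$, and each factor $q(C)/w(C)$ can be shared equally among the sites of $C$. So \eqref{weight} gives (M2), with $k$ in place of $r$. Adding a point to $Q$ takes a bounded number of moves, so (c) gives (M1) and rationality. Properties (i) and (ii) hold by construction. For (iii), expose the cell of $(o,i)$ first.
\endofproof

\sep

Fix $D\ge10^8$ such that $D-1$ is a prime congruent to $1$ modulo $4$, and put $\theta=D^{-7}$. There are $D$-regular graphs $\Gamma$ of arbitrarily large girth $\gamma$, with at most $D^{2\gamma}$ vertices, whose random walk has norm at most $2/\sqrt D$ on functions of mean zero \cite{LPS88}.

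A local symmetric stochastic kernel $P$ with rational values is \dfn{admissible} if it has norm at most $\theta$ on every $\ell^2(Z)$ and $P\ge\eta M$ entrywise for some $\eta>0$.

For a graph of degree at most $D$, let $A$ be its adjacency operator divided by $D$. Put $p_n(z)=\E z^{|S_n|}$, where $|S_n|$ is the distance from the start after $n$ steps of simple random walk on the $D$-regular tree. Thus $p_1(z)=z$, and $p_n(z)\to0$ for $0\le z<1$. For a forest $F$ on $Z\times I$, put
\[
A^{(n)}(x,y)=|I|^{-1}\sum_{i,i'}A_F^n\big((x,i),(y,i')\big).
\]

\begin{proposition}\label{forest}
Let $\mu$ be Markov and $P$ admissible. There is a finite partition $\PP$ into local events with the following property. For all $\ell$ and $\varepsilon>0$, after adding independent colours, there is a separated forest $F$ of degree at most $D$ such that:
\begin{itemize}
\item[(i)] $\E\sum_y|A^{(n)}(o,y)-p_n(P)(o,y)|\le\varepsilon$ for $1\le n\le2\ell$;
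\item[(ii)] every local function $f$ of the vertex $(o,i)$, with values in the unit ball of a Hilbert space, satisfies
\[
\langle A_Ff,f\rangle\le\tfrac18+2\,\|\E[f\mid\PP]\|_2 .
\]
\end{itemize}
\end{proposition}

\proof
By Lemma~\ref{ess}, we can choose $\PP$ so that the compression of $P$ to the functions orthogonal to $\PP$ has norm at most $1/10$.

Let $m\ge2$ be a common denominator for $P$. Choose a local permutation $t$ of $Z\times[m]$ that moves exactly $mP(x,y)$ points from site $x$ to site $y$. Orient the edges of $\Gamma$. For each edge $e$, let $\sigma_e=\beta_et\alpha_e$, where $\alpha_e$ and $\beta_e$ apply independent uniform permutations of $[m]$ at every site. These permutations are the new colours. Put $I=[m]\times V(\Gamma)$. For each edge $e=(u,u')$ and each $z\in Z\times[m]$, join $(z,u)$ to $(\sigma_ez,u')$. The resulting graph $F_0$ covers $\Gamma$.

Given $Z$, the sites along the lift of a non-backtracking path shorter than $\gamma$ perform a $P$-walk. For two vertex-disjoint lifts of lengths at most $n<\gamma$, any prescribed pair of trajectories is at most $4^n$ times as likely as for independent walks. Indeed, each $\sigma_e$ is specified at no more than two points. Also $P^n(x,y)\le\theta^n$.

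\step{First pruning.}
Choose $a>0$ so that balls of radius $an$ have at most $2^n$ points. Given $n_0\le\ell_0<\gamma$, delete the edges at every vertex from which some non-backtracking path of length $n\in[n_0,\ell_0]$ ends within $d$-distance $an$ of its start. This happens with probability at most $\sum_{n\ge n_0}(2D\theta)^n$. Take $n_0$ large, and then $\ell_0$ large enough for (H2). The remaining graph $F_1$ is a forest of $(\lambda,\lambda)$-quasi-isometrically embedded trees, with $\lambda$ independent of $\Gamma$.

\step{Second pruning.}
Two trees of $F_1$, or two disjoint subtrees, with a large enough mutual projection contain long paths that stay within some $c=c(\delta,\lambda)$ of each other. Shortening them, we find disjoint paths whose starts are $c$-close, whose ends are $c$-close, and of which the longer has length in $[\gamma/2,\gamma)$. Delete the edges at every vertex that starts the longer path of such a pair in $F_0$. Summing over the other start and over both paths in $\Gamma$, the probability is at most
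\[
C\gamma^2\,|V(\Gamma)|\,(4D^2\theta)^{\gamma/2}\le C\gamma^2(4/D)^{\gamma/2},
\]
with $C$ independent of $\Gamma$. What remains is a separated forest $F$. The proportion $\varepsilon_0$ of deleted edges is as small as we like.

For $F_0$ and $2\ell<\gamma$, the conditional mean of $A^{(n)}$ given $Z$ is $p_n(P)$. The contributions of vertices of $\Gamma$ more than $2n$ apart are conditionally independent. So (i) holds when $\Gamma$ is large and $\varepsilon_0$ is small.

\step{Proof of (ii).}
Let $T$ be the $F_1$-tree of $v=(o,i)$. Let $T^+$ be its $(\ell_0+1)$-neighbourhood in the universal cover of $F_0$. We can reveal $T^+$ outward from $v$, since the part already revealed decides which vertices belong to it next. Two edges of $T^+$ over the same edge of $\Gamma$ have distant sites when $\gamma$ is large. So no random permutation is consulted twice.

It follows that $T^+$, with its positions, is distributed as the corresponding part of a Markov chain indexed by the $D$-regular tree $\mathbb T$. In this chain, sites move by $P$, the coordinate in $[m]$ is refreshed uniformly, and the coordinate in $\Gamma$ follows a covering map.

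Let $f_1$ be the conditional expectation of $f$ given $Z$ and $T^+$, and put $f_2=f-f_1$. The operator $A_{F_1}$ respects this decomposition, because $T^+$ is the same for all vertices of $T$. Given $Z$ and $T^+$, the values of $f$ at distant vertices of $T$ are independent. Hence $|\langle A_{F_1}^nf_2,f_2\rangle|\le C(2/\sqrt D)^n$ for all $n$, and so $\langle A_{F_1}f_2,f_2\rangle\le2/\sqrt D$. Regarding $f_1$ as a function of the whole chain, we get
\[
\langle A_Ff,f\rangle\le\langle A_{\mathbb T}f_1,f_1\rangle+2/\sqrt D+2\varepsilon_0 .
\]

Let $\partial_j$ now be the martingale differences for the chain on balls of radius $j$ in $\mathbb T$, with $\partial_0$ the conditional expectation given $Z$ and $i$. For $j\ge1$, the $D$ branches at the root are conditionally independent given the ball of radius $j-1$. For $k\le j$, the ball of radius $k$ about a neighbour lies in that ball together with one branch. So $\|\partial_kA_{\mathbb T}\partial_j\|\le D^{-1/2}$. The operator is self-adjoint and tridiagonal, whence
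\[
\|A_{\mathbb T}-\partial_0A_{\mathbb T}\partial_0\|\le3/\sqrt D .
\]
Finally, $\partial_0A_{\mathbb T}\partial_0$ is the tensor product of $P$, the average over $[m]$, and the walk on $\Gamma$. Therefore, with $\bar f=\E[f\mid Z]$,
\[
\langle A_Ff,f\rangle\le\langle P\bar f,\bar f\rangle+7/\sqrt D+2\varepsilon_0 .
\]
By the choice of $\PP$, we have $\langle P\bar f,\bar f\rangle\le1/10+2\|\E[f\mid\PP]\|_2$. This proves (ii).
\endofproof

\sep

Let $\nu$ be a random network, now allowed a compact alphabet, in which distinct vertices almost surely have distinct colours. The $G$-orbit of a rooted network is then identified with its vertex set. Consider a real representation of the orbit relation and a section $\xi$ with $\|\xi(x)\|\le1$. Put $\varphi(x,y)=\langle\xi(x),\xi(y)\rangle$, using the representation to identify the fibres. Call $\varphi$ \dfn{diffuse} if $\one_O\xi$ is orthogonal to the invariant sections for every local event $O$. Equivalently, $\langle M^n\one_O\xi,\one_O\xi\rangle\to0$ for every such $O$.

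\begin{proposition}\label{gap}
Let $\mu$ be Markov, $P$ admissible, and $R_0$ given. There are a Markov measure $\mu'$, with additional colours, and a radius $R_1$ such that:
\begin{itemize}
\item[(i)] the $R_0$-ball, with its old colours, has the same law under $\mu$ and $\mu'$;
\item[(ii)] if $\nu$ is as above and its $R_1$-ball, after forgetting further colours, has the same law as under $\mu'$, then every diffuse $\varphi$ satisfies
\[
\E_\nu\sum_yP(o,y)\varphi(o,y)\le\tfrac12 .
\]
\end{itemize}
\end{proposition}

\proof
Take $\PP$ from Proposition~\ref{forest}, with no null atoms. Choose $\ell$ so that $|\PP|\,p_{2\ell}(1-\eta c_0)\le1/200$. Then choose $\varepsilon$ very small in terms of $\ell$ and $\PP$, and take $F$. Fix $r,R,g$ as in Proposition~\ref{fill}, with $r\ge R_0$ and so that types determine the atoms of $\PP$. We construct a model $\Theta$ of the required girth such that every function $\Xi$ from $\Theta$ to the unit ball of a Hilbert space satisfies
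\begin{equation}\label{poincare}
\langle A\Xi,\Xi\rangle\le\frac15+2\Big(\sum_{O\in\PP}\mu(O)^{-1}\|A^\ell(\one_O\Xi)\|_2^2\Big)^{1/2}.
\end{equation}
Norms on $\Theta$ use the uniform probability measure.

For a large and divisible $n$, take $nq(\tau)$ vertices of each type $\tau$. For each edge $e$ of $\Gamma$, choose a partial matching that has exactly the pair frequencies of the $F$-edges over $e$. This is possible because those frequencies are rational and symmetric. Conjugate the matchings by independent uniform type-preserving permutations of the vertices over the ends of $e$. Their union is a model $\Theta_0$. If $\bar\Xi$ is the average of $\Xi$ over each type, then
\[
\langle(\E A)\Xi,\Xi\rangle=\langle A_F\bar\Xi,\bar\Xi\rangle.
\]

The permutations have $nD$ entries in all, and a transposition changes the number of edges between two given sets by at most $4$. By Azuma's inequality, that number differs from its mean by more than $8n\sqrt D$ with probability at most $2e^{-2n}$. There are $4^n$ pairs of sets. So, by Grothendieck's inequality, with probability tending to $1$ all $\Xi$ satisfy
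\[
\langle A\Xi,\Xi\rangle\le\langle A_F\bar\Xi,\bar\Xi\rangle+64/\sqrt D
\le\frac17+2\Big(\sum_O\mu(O)^{-1}\|\mathrm{mean}(\one_O\Xi)\|^2\Big)^{1/2}.
\]
The second inequality is Proposition~\ref{forest}(ii). The proportion of missing edges is at most $\varepsilon$, so
\[
\|\mathrm{mean}(\one_O\Xi)\|\le\|A^\ell(\one_O\Xi)\|_2+\ell\varepsilon .
\]
Thus $\Theta_0$ satisfies \eqref{poincare} with $1/6$ in place of $1/5$. By concavity, so does a disjoint union of copies of $\Theta_0$.

The expected number of cycles shorter than the required girth is bounded as $n\to\infty$. So we may assume that only $o(n)$ edges lie on them. Choose a finite quotient of the free group on these edges in which no short non-trivial word dies. The associated cover $\Theta$ of $\Theta_0$ has the required girth. It differs from a disjoint union of copies of $\Theta_0$ in a proportion $o(1)$ of its edges. So it satisfies \eqref{poincare} for large $n$.

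Let $\mu'$ be given by Proposition~\ref{fill}. Choose $R_1$ large enough to see the cells, their types, and all the local rules used. Let $\nu$, $\xi$, $\varphi$ be as in (ii).

For each component $C$ of $\Theta$, consider networks together with an identification of one cell with $C$. By mass transport, $\nu$ induces a probability measure on these that does not depend on which vertex of $C$ serves as root. For $u\in C$, let $\Xi(u)$ be the square-integrable section over this space given by $\xi$ at the site of $u$. Put different components in orthogonal Hilbert spaces. By Proposition~\ref{fill}(iii),
\[
\langle A\Xi,\Xi\rangle=\langle A^{(1)}\xi,\xi\rangle,\qquad
\|A^\ell(\one_O\Xi)\|_2^2=\langle A^{(2\ell)}\one_O\xi,\one_O\xi\rangle .
\]

For any square-integrable section $\zeta$ orthogonal to the invariant ones,
\[
\langle(1\pm P)\zeta,\zeta\rangle\ge\eta\langle(1\pm M)\zeta,\zeta\rangle\ge\eta c_0\|\zeta\|^2 .
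\]
So $P$ has norm at most $1-\eta c_0$ on such sections. Since $\varphi$ is diffuse, Proposition~\ref{forest}(i) gives
\[
\|A^\ell(\one_O\Xi)\|_2^2\le p_{2\ell}(1-\eta c_0)\,\mu(O)+\varepsilon .
\]
Now \eqref{poincare} yields $\langle P\xi,\xi\rangle\le\varepsilon+1/5+2(1/100)^{1/2}\le1/2$.
\endofproof

\sep

We next turn an arbitrary local kernel into an admissible one. Put $\alpha=\theta^2/32$, and call a finite non-empty set $U$ \dfn{dense} for a kernel $K$ if $K(U,U)\ge\alpha|U|$.

\begin{lemma}\label{repair}
Let $\mu$ be Markov, and let $K$ be a local symmetric substochastic kernel with rational values. After adding independent colours, there is an admissible $P$ with $P(x,y)\ge\frac9{10}K(x,y)$ whenever $x,y$ lie outside a certain local set. This set is the union of a set of density at most $1/1000$ and a locally defined family of disjoint dense sets of bounded size.
\end{lemma}

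\proof
Hyperbolic graphs of bounded degree have property A \cite{Tu01}. So there are $R'$ and non-negative unit vectors $\zeta_x$, supported within $R'/2$ of $x$, with $\langle\zeta_x,\zeta_y\rangle\ge1/2$ whenever $K(x,y)>0$. To make $R'$ uniform, apply this to a dense sequence of networks of $\ZZ$ attached along a ray. For $f\ge0$, consider the functions $x\mapsto f(x)\zeta_x(z)$. They show that the norm of any kernel $0\le K_1\le K$ is at most twice the supremum of its norms on sets of diameter at most $R'$.

Add so many colours that a colour is repeated in $N_{2R'}(o)$ with probability at most $1/1000$. Remove the vertices where this happens. Among the remaining dense sets of diameter at most $R'$, select a maximal disjoint family greedily, running through their sets of colours in a fixed order. This is a local rule. Remove these sets too, and let $K_1$ be the restriction of $K$ to what is left.

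No set of diameter at most $R'$ is dense for $K_1$. For $f\ge0$ supported on such a set, integration over level sets gives $\sum K_1(x,y)\min(f(x)^2,f(y)^2)\le\alpha\|f\|^2$. By Cauchy--Schwarz, $\langle K_1f,f\rangle\le\sqrt{2\alpha}\,\|f\|^2$. Hence $\|K_1\|\le2\sqrt{2\alpha}=\theta/2$.

Put $u(x)=1-\frac9{10}\sum_yK_1(x,y)$, which lies in $[1/10,1]$. Define
\[
P(x,y)=\tfrac9{10}K_1(x,y)+\sum_z\frac{u(x)M^j(x,z)M^j(z,y)u(y)}{(M^ju)(z)} .
\]
This kernel is symmetric and stochastic. The second term dominates $M^{2j}/100$ and has norm at most $10(1-c_0)^{2j}$. So $P$ is admissible for large $j$.
\endofproof

\sep

\noindent{\it Proof of Theorem~\ref{reps}.}\enspace
We build Markov measures $\mu_n$ with increasing alphabets, and radii $\varrho_n\to\infty$, starting with the Cayley graph of $G$. Each alphabet gives countably many local symmetric substochastic rational kernels $K$. Arrange that each of them is treated at some stage.

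To treat $K$ at stage $n$, apply Lemma~\ref{repair} to $\mu_n$, and then Proposition~\ref{gap}. Take $R_0$ larger than $\varrho_n$ and than the ranges of all the rules used so far. This gives $\mu_{n+1}$. Take $\varrho_{n+1}>R_0+R_1$.

The laws of balls stabilize, and define a $G$-invariant measure $\nu$ on the space $\Omega$ of rooted networks coloured by the product alphabet. Each stage supplies colours that are independent on a ball of radius at least $\varrho_n$. So distinct vertices almost surely have distinct colours, and the orbits are infinite. Proposition~\ref{gap}(ii) holds for $\nu$ and every kernel $P$ that we constructed.

Call an ergodic component of $\nu$ \dfn{bad} if its orbit relation carries a diffuse $\varphi$ and a measurable symmetric stochastic kernel $K_0$ such that
\[
K_0(U,U)\le\tfrac\alpha2|U|\ \text{ for all finite }U,\qquad
\varphi=1\ \text{ wherever }K_0>0 .
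\]
Code bounded functions on $G\times\Omega$ by their integrals over cylinder sets. In these codes the conditions above, including positive definiteness of $\varphi$, are Borel. So the bad components form an analytic set, of measure $\beta$ say. By the Jankov--von Neumann theorem we can select $K_0$ and $\varphi$ measurably on it. Extend both by zero on the other components. The resulting $\varphi$ is diffuse for $\nu$.

Approximate $K_0$ by a local kernel, symmetrize it, and divide each entry by the maximum of $1$ and its two row sums. This gives a kernel $K$ on our list for which $e(x)=\sum_y|K(x,y)-K_0(x,y)|$ has mean at most $\alpha/1000$. Let $P$ be the kernel made when $K$ was treated.

Every dense set $U$ satisfies $\sum_{x\in U}e(x)\ge\alpha|U|/2$. By mass transport, the set removed in Lemma~\ref{repair} has measure at most $3/1000$. So $P$ gives mass at least $\frac9{10}(\beta-\frac7{1000})$ to pairs with $\varphi=1$. Its total mass on the bad components is $\beta$, and $\varphi\ge-1$. Therefore
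\[
\tfrac12\ \ge\ \E_\nu\sum_yP(o,y)\varphi(o,y)\ \ge\ \tfrac9{5}\big(\beta-\tfrac7{1000}\big)-\beta .
\]
Hence $\beta<1$. Let $\RR$ be the orbit relation of a component that is not bad and has infinite orbits. It inherits property (T) from $G$.

Suppose that a representation of $\RR$ with no non-zero invariant section has a non-zero section $\xi$ invariant under a nowhere amenable subrelation $\Sub$ of some $\RR|A$. Shrinking $A$ and normalizing, we may assume $\|\xi(x)\|=1$ on $A$. Attach each point outside $A$ to an equivalent point of $A$, and extend $\Sub$ and $\xi$ accordingly. Then $\Sub$ is nowhere amenable on $\Omega$, and the real part $\varphi$ of $\langle\xi(x),\xi(y)\rangle$ is diffuse and equals $1$ on $\Sub$.

A non-amenable relation contains, on a set of positive measure, a graphing of bounded degree whose components have a uniformly positive isoperimetric constant \cite{CFW81,Ka97}. By exhaustion, $\Omega$ is a countable disjoint union of such sets for $\Sub$. On each of them, a high power of the symmetric lazy walk has norm at most $\alpha/2$ on every class. Together these kernels form a $K_0$ as above. So the component is bad, a contradiction. The last assertion of the theorem is proved next.
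\endofproof

\sep

\noindent{\it Proof of Theorem~\ref{main}.}\enspace
Let $\RR$ be as in Theorem~\ref{reps}. It is non-amenable, since it has infinite classes and property (T). Given $\Sub\subset\RR$, let $\Omega_0$ be the largest invariant set on which $\Sub$ is amenable, hence hyperfinite \cite{CFW81}.

Consider the representation of $\RR$ with fibres $\ell^2([x]_\RR/\Sub)$. Let $\xi(x)$ be the point mass at the $\Sub$-class of $x$. This section is $\Sub$-invariant. The values of the $\RR$-invariant sections span a subrepresentation, and its orthogonal complement has no non-zero invariant section. By Theorem~\ref{reps}, the component of $\xi$ in that complement vanishes outside $\Omega_0$.

So there are countably many $\RR$-invariant sections $\zeta_i$ such that the $\Sub$-invariant sets
\[
\{x\notin\Omega_0:\ \|\xi(x)-\zeta_i(x)\|<1/2\}
\]
cover $\Omega\setminus\Omega_0$. If two $\RR$-equivalent points $x,y$ lie in one of these sets, then $\|\xi(x)-\xi(y)\|<1$. Distinct point masses are at distance $\sqrt2$, so $(x,y)\in\Sub$. Making the sets disjoint gives the partition.
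\endofproof

\sep

\noindent{\it Proof of Cor.~\ref{cor}.}\enspace
Restrictions of $\RR$ to sets of positive measure have infinite classes and property (T), so they are not treeable \cite{AS90}. The first statement follows, and the second is immediate from Theorem~\ref{main}. If the kernel of a cocycle is not hyperfinite, the cocycle is trivial on some $\RR|\Omega_i$ of positive measure. By ergodicity it is then a coboundary.
\endofproof

\medskip
\noindent{\it Proof of Cor.~\ref{factor}.}\enspace
Every von Neumann algebra between $L^\infty(\Omega)$ and $L(\RR)$ is $L(\Sub)$ for a subrelation $\Sub$ \cite{Ao03}. It is a factor exactly when $\Sub$ is ergodic, and amenable exactly when $\Sub$ is hyperfinite \cite{CFW81}.
\endofproof

\sep

The actions constructed here are not free: the closed cells give stabilizers. Also, Corollary~\ref{factor} says nothing about subfactors that do not contain the Cartan subalgebra. Two problems are therefore left open.

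\medskip\noindent
\textbf{Question:} Can a relation as in Theorem~\ref{main} be generated by a free action of a countable group? Is there a non-amenable II$_1$ factor all of whose irreducible subfactors of infinite index are hyperfinite?

\begin{thebibliography}{DGO17}
\small
\bibitem[AS90]{AS90} S.~Adams and R.~Spatzier, Kazhdan groups, cocycles and trees, \emph{Amer. J. Math.} 112 (1990).
\bibitem[Ao03]{Ao03} H.~Aoi, A construction of equivalence subrelations for intermediate subalgebras, \emph{J. Math. Soc. Japan} 55 (2003).
\bibitem[Bo03]{Bo03} L.~Bowen, Periodicity and circle packings of the hyperbolic plane, \emph{Geom. Dedicata} 102 (2003).
\bibitem[Bo19]{Bo19} L.~Bowen, Finitary random interlacements and the Gaboriau--Lyons problem, \emph{Geom. Funct. Anal.} 29 (2019).
\bibitem[BHI18]{BHI18} L.~Bowen, D.~Hoff and A.~Ioana, von Neumann's problem and extensions of non-amenable equivalence relations, \emph{Groups Geom. Dyn.} 12 (2018).
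\bibitem[CI10]{CI10} I.~Chifan and A.~Ioana, Ergodic subequivalence relations induced by a Bernoulli action, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem[CFW81]{CFW81} A.~Connes, J.~Feldman and B.~Weiss, An amenable equivalence relation is generated by a single transformation, \emph{Ergodic Theory Dynam. Systems} 1 (1981).
\bibitem[Co14]{Co14} R.~Coulon, On the geometry of Burnside quotients of torsion free hyperbolic groups, \emph{Internat. J. Algebra Comput.} 24 (2014).
\bibitem[DGO17]{DGO17} F.~Dahmani, V.~Guirardel and D.~Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} 245 (2017).
\bibitem[GL09]{GL09} D.~Gaboriau and R.~Lyons, A measurable-group-theoretic solution to von Neumann's problem, \emph{Invent. Math.} 177 (2009).
\bibitem[Gr03]{Gr03} M.~Gromov, Random walk in random groups, \emph{Geom. Funct. Anal.} 13 (2003).
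\bibitem[JW26]{JW26} B.~Jiang and W.~Wu, Thompson's group factor and the von Neumann--Day problem, arXiv:2612.20580.
\bibitem[Ka97]{Ka97} V.~Kaimanovich, Amenability, hyperfiniteness, and isoperimetric inequalities, \emph{C. R. Acad. Sci. Paris} 325 (1997).
\bibitem[KR14]{KR14} I.~Kapovich and K.~Rafi, On hyperbolicity of free splitting and free factor complexes, \emph{Groups Geom. Dyn.} 8 (2014).
\bibitem[LPS88]{LPS88} A.~Lubotzky, R.~Phillips and P.~Sarnak, Ramanujan graphs, \emph{Combinatorica} 8 (1988).
\bibitem[Ol80]{Ol80} A.~Ol'shanskii, On the question of the existence of an invariant mean on a group, \emph{Uspekhi Mat. Nauk} 35 (1980).
\bibitem[Ol93]{Ol93} A.~Ol'shanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, \emph{Internat. J. Algebra Comput.} 3 (1993).
\bibitem[OAI26]{OAI26} OpenAI, Thompson's group $F$ is nonamenable, preprint, 2026.
\bibitem[Os07]{Os07} D.~Osin, Peripheral fillings of relatively hyperbolic groups, \emph{Invent. Math.} 167 (2007).
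\bibitem[PS00]{PS00} I.~Pak and T.~Smirnova-Nagnibeda, On non-uniqueness of percolation on nonamenable Cayley graphs, \emph{C. R. Acad. Sci. Paris} 330 (2000).
\bibitem[Tu01]{Tu01} J.-L.~Tu, Remarks on Yu's ``property A'' for discrete metric spaces and groups, \emph{Bull. Soc. Math. France} 129 (2001).
\end{thebibliography}

\end{document}
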